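\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\E{\mathcal{E}}
\def\H{\mathcal{H}}
\def\J{\mathcal{J}}
\def\NN{\mathcal{N}}
\def\O{\mathcal{O}}
\def\a{\mathfrak{a}}
\def\bb{\mathfrak{b}}
\def\mm{\mathfrak{m}}
\def\D{\Delta}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Nlt}{Nlt}

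\begin{document}

\title[Hypersurfaces in Grassmannians]{Log canonical thresholds and
birational rigidity of hypersurfaces in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Let $G=G(k,N)$ be the Grassmannian of $k$ dimensional subspaces of $\C^N$,
where $2\leq k\leq N-2$, and let $X\subset G$ be a smooth hypersurface of
degree $d$ with respect to the Pl\"ucker embedding. Given a linear system
$\H\subseteq|\O_X(m)|$, we put $\D=\frac1m\H$. The purpose of this paper is
to bound from below the log canonical threshold $\lc(X,\D)$, assuming nothing
about $X$ beyond smoothness. The motivation comes from birational geometry:
the bounds imply that every smooth Fano hypersurface of index one in $G$ is
birationally superrigid, once $N/k$ exceeds an absolute constant.

On a smooth hypersurface in projective space, estimates of this kind start
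from an inequality of Pukhlikov (\cite{Pu2}, Proposition~5), by which $\D$ has
multiplicity at most one away from a finite set. In a Grassmannian this
fails: already a hyperplane section can have multiplicity $k$ in codimension
$k^2$. In the first section we bound the Samuel multiplicities of the
multiplier ideals of $\D$ instead. Combined with the inequality of de Fernex,
Ein and Musta\c{t}\u{a} between multiplicities and log canonical thresholds
\cite{dFEM2}, this shows that non log terminal loci have either small
codimension or small dimension, in the following sense.

\begin{thm}\label{intro1}
Let $0<t<\lambda$ be rational numbers, and let $i$ be an integer with
$$
i>\frac{27}{4}\cdot\frac{k\lambda t}{\lambda-t}.
$$
If the non log terminal locus of $(X,\lambda\D)$ has codimension greater than
$i$, then the non log terminal locus of $(X,t\D)$ has dimension less than $2i$.
\end{thm}

The proof uses reduction to positive characteristic, together with a
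version of Pukhlikov's residual intersections in which cones are replaced by
families of translates.

In the second section we study the singularities of $\D$ in small
codimension, using curves that lie in the linear subspaces of $G$. Loci of
small dimension are treated in the third section, by a vanishing argument of
Zhuang \cite{Zh} and the degeneration to monomial ideals of \cite{dFEM1} and
\cite{dFEM2}. These steps give

\begin{thm}\label{intro2}
For every $\epsilon>0$ there is a constant $C(\epsilon)$ with the following
property. If $N\geq C(\epsilon)k$ and $3\leq d\leq N$, then
$$
\lc(X,\D)\geq 1-\epsilon.
$$
If in addition $\H$ has no fixed components, then
$$
\lc(X,\D)\geq\frac{25}{24}-\epsilon.
$$
\end{thm}

The last section contains the application to birational rigidity. The first
example of a birationally superrigid variety was the smooth quartic threefold
of Iskovskikh and Manin \cite{IM}. For hypersurfaces of degree $N$ in $\P^N$,
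superrigidity was proven for general members by Pukhlikov \cite{Pu1}, for all
smooth members with $4\leq N\leq12$ by de Fernex, Ein and Musta\c{t}\u{a}
\cite{dFEM1}, and for all smooth members with $N\geq4$ by de Fernex
\cite{dF}. After work of Suzuki \cite{Su}, Zhuang \cite{Zh} proved it for all
smooth complete intersections of index one whose dimension is at least ten
times the codimension. The results on arbitrary smooth members in
\cite{dFEM1}, \cite{dF}, \cite{Su} and \cite{Zh} all rest on Pukhlikov's
inequality or on its extension to complete intersections.

For hypersurfaces in Grassmannians, Yoshino \cite{Yo} and Lange and Zhang
\cite{LZ} have proven stable irrationality in a wide range of degrees. Their
arguments are by degeneration, apply to very general members, and do not
describe the Mori fiber spaces birational to $X$. We prove the analogue of
the theorems of de Fernex and Zhuang.

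\begin{thm}\label{intro3}
If $k\geq2$ and $N\geq10^6k$, then every smooth hypersurface of degree $N-1$
in $G(k,N)$ is birationally superrigid.
\end{thm}

We have not tried to optimize the constant. The method does require $N/k$ to
be large, and we make no claim about the remaining Grassmannians (see
Remark~\ref{range}).

\section{Multiplicities of multiplier ideals}

The following notation is used throughout the paper. We write $V=\C^N$, and
we denote by $U$ and $Q$ the tautological subbundle and quotient bundle on
$G$, so that $T_G=U^*\otimes Q$. The hypersurface $X$ is defined by
$F\in H^0(G,\O_G(d))$, and has dimension $n=k(N-k)-1$. Every $\xi\in\End(V)$
induces a vector field on $G$, and these vector fields generate $T_G$. The
derivative $\xi F\in H^0(G,\O_G(d))$ vanishes at $x\in X$ if and only if
$\xi(x)\in T_xX$. As $X$ is smooth, the sections $\xi F$ have no common zero
on $X$.

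Let $\H\subseteq|\O_X(m)|$ be a nonempty linear system, with $m\geq1$ and
base ideal $\bb$, and let $\D=\frac1m\H$. We say that $\H$ is {\it movable}
if it has no fixed components. For a prime divisor $E$ over $X$, we denote by
$A(E)$ its log discrepancy, and we put $\ord_E\D=\frac1m\ord_E\bb$. The pair
$(X,t\D)$ is log terminal if $t\ord_E\D<A(E)$ for all $E$. Its non log
terminal locus $\Nlt(t\D)$ is the zero set of the multiplier ideal
$\J(t\D)=\J(\bb^{t/m})$; our reference for these ideals is \cite{Laz}. All
coefficients are rational.

If $A(E)\leq t\ord_E\D$ and $\lambda>t$, then
$\ord_E\J(\lambda\D)>\lambda\ord_E\D-A(E)\geq\frac{\lambda-t}{t}A(E)$.
Hence, on any smooth variety,
\begin{equation}\label{margin}
\lc_x\big(\J(\lambda\D)\big)\leq\frac{t}{\lambda-t}
\quad\text{for every } x\in\Nlt(t\D).
\end{equation}

Suppose that an ideal $\a\subset\O_X$ vanishes on an irreducible subvariety
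$Z$, and let $1\leq i\leq n$. We consider the germs
$\gamma:\Spec\C[[\tau_1,\ldots,\tau_i]]\to X$ centered at points of $Z$, and
define
$$
e_i(\a,Z)=\min_\gamma\, e(\gamma^{-1}\a).
$$
Here $e$ is the Samuel multiplicity, taken to be infinite if the ideal is not
zero dimensional. The colength of $\gamma^{-1}\a^r+(\tau)^{r'}$ is an upper
semicontinuous function of a finite jet of $\gamma$, and these jets form an
irreducible variety. Therefore the minimum is attained by a very general
germ. If it is finite, we may take this germ to be the completion of a smooth
subvariety. Log canonical thresholds can only decrease under restriction to a
smooth subvariety, so for general $x\in Z$ we get
\begin{equation}\label{local}
\lc_x(\a)\geq\frac{i}{e_i(\a,Z)^{1/i}}
\qquad\text{and}\qquad
\lc_x(\a)\geq\frac{1}{\ord_Z\a}+\frac{\ord_Z\a}{e_2(\a,Z)}.
\end{equation}
Indeed, for a zero dimensional ideal in $i$ variables the first inequality is
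\cite{dFEM2}, Theorem~0.1, and in two variables the second one is the
inequality of Demailly and Pham \cite{DP}.

The main result of this section is the following bound. It requires no
hypothesis on $d$ or $N$.

\begin{thm}\label{mult}
Let $i\geq1$, and suppose that $\Nlt(\lambda\D)$ has codimension greater than
$i$ in $X$. If $Z\subseteq\Nlt(\lambda\D)$ is an irreducible subvariety of
dimension at least $2i$, then
$$
e_i\big(\J(\lambda\D),Z\big)\leq\binom{3i}{i}(k\lambda)^i.
$$
\end{thm}

\begin{eg}
Let $N$ be large, and let $V_0\subset V$ be a general subspace of codimension
$k+i$. The maximal minors of $U\to V/V_0$ span a linear system
$\H\subset|\O_X(1)|$, whose base locus has codimension $i+1$. It has
multiplicity $k$ along $Z=X\cap G(k,V_0)$, which has codimension $k(k+i)$.
For $i=0$ this is the hyperplane section mentioned in the Introduction. For
$i\geq1$ and $\lambda>k+i$, blowing up $Z$ gives
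$$
e_i\big(\J(\lambda\D),Z\big)\geq k^i(\lambda-k-i)^i.
$$
Letting $\lambda$ grow, we see that Theorem~\ref{mult} is sharp up to the
binomial coefficient.
\end{eg}

\begin{proof}[Proof of Theorem~\ref{intro1}]
Suppose that $\Nlt(t\D)$ has a component $Z$ of dimension at least $2i$.
Since $\binom{3i}{i}\leq(27/4)^i$, Theorem~\ref{mult}, (\ref{local}) and
(\ref{margin}) give, for general $x\in Z$,
$$
\frac{4i}{27k\lambda}\leq\lc_x\big(\J(\lambda\D)\big)\leq\frac{t}{\lambda-t}.
$$
This contradicts the choice of $i$.
\end{proof}

Before proving Theorem~\ref{mult}, we collect some facts on reduction to
positive characteristic. We spread out the finitely many objects under
consideration over a finitely generated subring $A_0\subset\C$. By
{\it reduction modulo $p\gg0$} we mean the geometric fiber over a closed
point, of residue characteristic $p$, in a sufficiently small dense open
subset of $\Spec A_0$. We keep the same notation for the reduced objects. As
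usual, $\a^{[p]}$ is the ideal generated by the $p$th powers of the elements
of $\a$.

\begin{lem}\label{modp}
Let $\a\subseteq\O_X$ be a nonzero ideal, and let $c>0$. After reduction
modulo $p\gg0$, the following hold:
\begin{enumerate}
\item $\a^{\lceil cp\rceil}\subseteq\J(\a^c)^{[p]}$.
\item $\a^{\lceil cp\rceil}\not\subseteq\mm_x^{[p]}$, for every closed point
$x$ outside the zero set of $\J(\a^c)$.
\end{enumerate}
\end{lem}

\begin{proof}
On a smooth variety, the test ideal $\tau(\a^c)$ is the smallest ideal $I$
such that $\a^{\lceil cp^e\rceil}\subseteq I^{[p^e]}$ for all $e\geq1$ (see
\cite{BMS}, Section~2). Choose $c'>c$ with $\J(\a^{c'})=\J(\a^c)$. By
\cite{HY}, Theorem~6.8, for $p\gg0$ the reduction of this multiplier ideal is
equal to both $\tau(\a^c)$ and $\tau(\a^{c'})$. This gives (1).

Suppose that $\a$ is locally generated by $r$ elements, and put
$a=\lceil cp\rceil$. We may assume that $c'p\geq a+r$. If
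$\a^a\subseteq\mm_x^{[p]}$, then for every $e\geq1$
$$
\a^{\lceil c'p^e\rceil}\subseteq\a^{(a+r)p^{e-1}}
\subseteq(\a^a)^{[p^{e-1}]}\subseteq\mm_x^{[p^e]}.
$$
Thus $\tau(\a^{c'})\subseteq\mm_x$, which gives (2).
\end{proof}

In characteristic $p$, we denote by $\Theta^j(\E)$ the degree $j$ part of the
quotient of the symmetric algebra of a vector bundle $\E$ by the ideal
generated by the $p$th powers of linear forms. It is a vector bundle, with a
local basis given by the monomials of degree $j$ in which every exponent is
less than $p$. For $h\in H^0(X,\O_X(b))$ and a closed point $x$, we put
$$
o_x(h)=\sup\{j\mid h\in\mm_x^j+\mm_x^{[p]}\}.
$$
This is finite if and only if $h\notin\mm_x^{[p]}$. In local coordinates
$z_1,\ldots,z_n$, it is the least $|\alpha|$ such that
$\partial^\alpha h(x)\neq0$ and all $\alpha_l<p$. In particular, it is upper
semicontinuous in $x$. If $j=o_x(h)$ is finite, the class of $h$ in
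$\Theta^j(T_x^*X)\otimes\O(b)$ is called the {\it leading form} of $h$ at $x$.

\begin{lem}\label{leading}
Let $Z\subseteq X$ be an irreducible closed subvariety, and suppose that the
general value $j$ of $o_x(h)$ on $Z$ is finite.
\begin{enumerate}
\item The leading forms of $h$ at the general points of $Z$ are the values of
a section $\phi\in H^0\big(Z,\Theta^j(\Omega_X)\otimes\O_Z(b)\big)$. If $h$
lies in $J^{[p]}$ for an ideal $J$, then the local coefficients of $\phi$ lie
in $J^{[p]}\O_Z$.
\item At a smooth point $x$ of $Z$, we have
$\phi(x)\in\Theta^j(\NN_x^*)\otimes\O(b)$, where $\NN_x=T_xX/T_xZ$.
\end{enumerate}
\end{lem}

\begin{proof}
At every $x\in Z$ we have $o_x(h)\geq j$, so $h$ has a well defined class
modulo $\mm_x^{j+1}+\mm_x^{[p]}$ in $\Theta^j(T_x^*X)\otimes\O(b)$. Locally,
these classes are the values of
$$
\phi=\sum_{|\alpha|=j,\ \alpha_l<p}
\frac{\partial^\alpha h}{\alpha!}\Big|_Z\,(dz)^\alpha.
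$$
Since derivations preserve $J^{[p]}$, we get (1). For (2), choose coordinates
in which $Z$ is defined by $z_1,\ldots,z_c$. If $\alpha_l>0$ for some $l>c$,
then $\partial^\alpha h=\partial_l\partial^\beta h$ with $|\beta|=j-1$. The
function $\partial^\beta h$ vanishes on $Z$ and $\partial_l$ is tangent to
$Z$, hence $\partial^\alpha h$ vanishes on $Z$.
\end{proof}

We also need a construction of residual varieties, which makes sense in any
characteristic. Let $S\subseteq X$ be an irreducible closed subvariety of
dimension $s$, and let $\xi_1,\ldots,\xi_i\in\End(V)$. For $\tau\in\A^i$ and
$0\leq l\leq i$, we put
$$
g_l(\tau)=1+\tau_1\xi_1+\dots+\tau_l\xi_l,
\qquad
F_l(x,\tau)=F\big((\wedge^kg_l(\tau))\,\hat x\big),
$$
where $\hat x$ is a Pl\"ucker vector of $x\in S$. Thus $F_0=0$, and
$$
P_l=\frac{F_l-F_{l-1}}{\tau_l}\qquad(1\leq l\leq i)
$$
is polynomial in $\tau$, with $P_l(x,0)=\xi_lF(x)$. Let
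$\Omega\subseteq\A^i$ be the open set where all $g_l(\tau)$ are invertible,
and let $R\subseteq S\times\Omega$ be defined by $P_1,\ldots,P_i$. All the
$F_l$ vanish on $R$, so $\psi(x,\tau)=g_i(\tau)x$ defines a morphism
$$
\psi:R\longrightarrow X.
$$

Suppose that $\wedge^kg_i(\tau)$ has degree at most $\ell$ in $\tau$; one can
always take $\ell=k$. Consider the very ample line bundle
$L=\O_S(1)\boxtimes\O_{\P^i}(\ell)$ on $S\times\P^i$. Then $\psi$ is given by
sections of $L$, the $P_l$ extend to sections of $L^d$, and
\begin{equation}\label{degree}
(L^{s+i})=\ell^{\,i}\binom{s+i}{i}\deg S.
\end{equation}

\begin{lem}\label{general}
Let $\Sigma\subset X$ be a closed subset of codimension greater than $s$. If
$\xi_1,\ldots,\xi_i$ are general, then
$\psi^{-1}(\Sigma)\subseteq S\times\{0\}$.
\end{lem}

\begin{proof}
Fix $(x,\tau)$ with $\tau\neq0$, and let $l_0$ be the largest index such that
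$\tau_{l_0}\neq0$. We choose $\xi_1,\xi_2,\ldots$ in turn, with all
$g_l(\tau)$ invertible, and count the conditions for $(x,\tau)$ to lie in
$\psi^{-1}(\Sigma)$. When we come to $\xi_l$, the point $y=g_{l-1}(\tau)x$
lies on $X$.

If $\tau_l=0$, then $P_l=0$ says that $\xi_lg_{l-1}(\tau)^{-1}$ is tangent to
$X$ at $y$, which is one condition on $\xi_l$. If $\tau_l\neq0$, then
$g_l(\tau)$ ranges over $\GL(V)$, and $P_l=0$ says that $g_l(\tau)x\in X$,
which is again one condition. For $l=l_0$ we have
$g_l(\tau)x=\psi(x,\tau)$, and asking this point to lie in $\Sigma$ imposes
more than $s$ further conditions. The total exceeds
$s+i=\dim(S\times\A^i)$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
We put $J=\J(\lambda\D)$ and $e=e_i(J,Z)$, and choose an irreducible
subvariety $S\subseteq Z$ of dimension $2i$. By Bertini's theorem, $2i$
general divisors of the form $\xi F=0$ meet $S$ transversally, in
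$d^{2i}\deg S$ smooth points. This condition is open, so it still holds after
reduction modulo $p\gg0$.

The jets of germs centered on the model of $Z$ over $A_0$ form an irreducible
scheme, whose generic point has characteristic zero. By the semicontinuity
used in the definition of $e_i$, we have also in characteristic $p$
\begin{equation}\label{semicont}
e(\gamma^{-1}J)\geq e
\quad\text{for every $i$ dimensional germ $\gamma$ centered on $Z$.}
\end{equation}

From now on we work modulo $p$. Let $a=\lceil\lambda p/m\rceil$ and $b=am$.
We fix a basis of the space of sections defining $\H$, and denote by
$M\subset H^0(X,\O_X(b))$ the finite set of monomials of degree $a$ in this
basis. By Lemma~\ref{modp}, every $h\in M$ lies in $J^{[p]}$, and for every
$x$ outside the zero set $V(J)$ there is $h\in M$ with $o_x(h)<\infty$. We
stratify $X$ by smooth, irreducible, locally closed subsets, so that $V(J)$
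is a union of strata, and $o_x(h)$ is constant on each stratum for every
$h\in M$.

Let $\eta_1,\ldots,\eta_i\in\End(V)$, and let $Y\subset X$ be the set defined
by $\eta_1F=\dots=\eta_iF=0$. For $y\in Y$, the vectors $\eta_l(y)$ lie in
$T_yX$. We call $y$ {\it good} if $y\notin V(J)$, and these vectors span the
normal space in $X$ to the stratum through $y$.

For general $\eta_l$, the closure $\Sigma$ of the set of points of $Y$ which
are not good has codimension greater than $2i$ in $X$. To see this, we count
conditions on $(y,\eta_1,\ldots,\eta_i)$. For $y$ to lie in $Y$ and in a given
stratum of codimension $c$ is a condition of codimension $c+i$, which is
enough if $c>i$. If $c\leq i$, then the stratum is disjoint from $V(J)$, and
the failure of $i$ vectors to span a $c$ dimensional space imposes $i-c+1$
more conditions.

\begin{lem}\label{bezout}
Let $W$ be an integral projective variety of dimension $r$, let
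$\psi:W\to X$ be a morphism with image in $Y$, and put $H=\psi^*\O_X(1)$.
Suppose that $\Gamma\subseteq\psi^{-1}(V(J))$ is a finite set, and that a
punctured neighbourhood of $\Gamma$ in $W$ is mapped to good points. Then
$$
\sum_{w\in\Gamma}e(J\O_{W,w})\leq(b/p)^r\,(H^r\cdot W).
$$
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being clear. As $H$ is nef, we may
assume that $\Gamma\neq\emptyset$. A general point $y$ of $\psi(W)$ is then
good. Choose $h\in M$ such that $j=o_y(h)$ is finite, and let $\phi$ be the
section on $\psi(W)$ given by Lemma~\ref{leading}.

The $\eta_l$ define a homomorphism $\O_W^{\oplus i}\to\psi^*T_X$. Pulling
back $\phi$ along it, we get a section of
$\Theta^j(\O_W^{\oplus i})\otimes H^b$. This section is nonzero. Indeed, by
Lemma~\ref{leading}(2) applied to the closure of the stratum through $y$, the
form $\phi(y)$ comes from the normal space to that stratum, and this space is
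spanned by the $\eta_l(y)$. Let $\sigma\in H^0(W,H^b)$ be a nonzero coordinate
of the section. By Lemma~\ref{leading}(1), $\sigma$ lies locally in $J^p\O_W$.

Write ${\rm div}(\sigma)=\sum n_\beta W_\beta$. For $w\in\Gamma$, the
associativity formula and \cite{Mat}, Theorem~14.9 give
$$
\sum_{W_\beta\ni w}n_\beta\,e(J\O_{W_\beta,w})
=e\big(J\cdot\O_{W,w}/(\sigma)\big)\geq p\cdot e(J\O_{W,w}).
$$
Since $\sum n_\beta(H^{r-1}\cdot W_\beta)=b\,(H^r\cdot W)$, we conclude by
applying the induction hypothesis to each $W_\beta$.
\end{proof}

We return to the proof of the theorem. Having fixed general $\eta_l$, we
choose general $\xi_1,\ldots,\xi_i$, and consider $\psi:R\to X$ constructed
from $S$, with $\ell=k$. Let $R'\subseteq R$ be defined by the sections
$\psi^*(\eta_lF)$, and let $\Gamma=R'\cap(S\times\{0\})$.

On $S\times\{0\}$, the $2i$ equations of $R'$ restrict to the $\xi_lF$ and the
$\eta_lF$. Hence $\Gamma$ consists of $d^{2i}\deg S$ points, and at each of
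them $R'$ is smooth of dimension $i$. By (\ref{semicont}), we have
$e(J\O_{R',w})\geq e$ for all $w\in\Gamma$. By Lemma~\ref{general}, every
point of $R'\setminus\Gamma$ is mapped to a good point.

Let $R_1,\ldots,R_q$ be the closures in $S\times\P^i$ of the components of
$R'$ which meet $\Gamma$. They are components of the zero locus of $2i$
sections of $L^d$, so the refined B\'ezout theorem (\cite{Fulton},
Section~12.3) gives $\sum_\nu(L^i\cdot R_\nu)\leq d^{2i}(L^{3i})$. Let $W_\nu$
be the closure of the graph of $\psi$ over $R_\nu$. On $W_\nu$, both $L$ and
$H$ are nef and $L\otimes H^{-1}$ has a nonzero section, hence
$(H^i\cdot W_\nu)\leq(L^i\cdot R_\nu)$. We apply Lemma~\ref{bezout} to each
$W_\nu$ and use (\ref{degree}) to obtain
$$
e\cdot d^{2i}\deg S\leq(b/p)^i\,d^{2i}\,k^i\binom{3i}{i}\deg S.
$$
As $p$ goes to infinity, $b/p$ tends to $\lambda$, and the theorem follows.
\end{proof}

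\begin{rmk}
The induction in Lemma~\ref{bezout} is similar to the one behind Demailly's
self-intersection inequality \cite{De}, whose error term depends on the twist
needed to make the tangent bundle nef. Here we pay instead with the equations
$\eta_lF=0$, and their degrees cancel from the two sides of the final
inequality. The relation between Frobenius powers and derivatives of order
less than $p$ in each variable is familiar from \cite{ABL} and \cite{BMS}.
\end{rmk}

\section{Singularities in small codimension}

In this section we check the hypothesis of Theorem~\ref{intro1}. For a
movable system, it is essential to do so with some $\lambda>1$. Recall that
$Z$ is a center of non canonicity for $(X,\D)$ if it is the center of a
divisor $E$ with $\ord_E\D>A(E)-1$.

\begin{thm}\label{small}
Suppose that $d\geq3$, and let $Z\subset X$ be an irreducible subvariety of
codimension $c\geq1$, where $2c+2k\leq N$.
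\begin{enumerate}
\item The pair $(X,\D)$ is log canonical at the generic point of $Z$.
\item If $\H$ is movable, then $(X,\frac{25}{24}\D)$ is log canonical at the
generic point of $Z$, and $Z$ is not a center of non canonicity for $(X,\D)$.
\end{enumerate}
\end{thm}

The proof depends on the position of $Z$ with respect to the linear subspaces
of $G$. For $x\in G$ and a nonzero $u\in U_x^*$, the subspaces of $V$ which
contain $\ker u$ form a linear space $\Lambda_u\simeq\P^{N-k}$ in $G$. It
passes through $x$, and $T_x\Lambda_u=u\otimes Q_x$.

Along $X$ we regard $dF$ as a homomorphism $Q\to U(d)$. Let
$X^\circ\subseteq X$ be the open set where it is surjective. Equivalently,
$x\in X^\circ$ if $T_xX$ contains none of the spaces $u\otimes Q_x$. The first
lemma is an analogue of Zak's theorem on tangencies \cite{Zak}.

\begin{lem}\label{rank}
The complement of $X^\circ$ has codimension at least $N-2k+1$ in $X$.
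\end{lem}

\begin{proof}
Let $\pi:{\rm Fl}(k-1,k;V)\to G'=G(k-1,V)$ be the projection; its fibers are
the spaces $\Lambda_u$. The flags $(\ker u\subset U_x)$ such that $x\in X$ and
$u\otimes Q_x\subseteq T_xX$ form a closed set, which maps onto
$X\setminus X^\circ$. Let $\Phi$ be an irreducible component of this set, and
let $B=\pi(\Phi)$.

Along $\Phi$, the differential $dF$ is a nowhere vanishing section of
$\pi^*\Omega_{G'}\otimes\O(d)$. It annihilates the tangent spaces to $\Phi$.
By generic smoothness, its restriction to the fiber $\Phi_y$ over a general
$y\in B$ takes values in the conormal space to $B$ at $y$. We thus have
$\codim(B,G')$ sections of the ample line bundle $\O(d)$ with no common zero
on the projective set $\Phi_y$. Therefore $\dim\Phi_y<\codim(B,G')$, and
$$
\dim\Phi\leq\dim G'-1=n-(N-2k+1).\qedhere
$$
\end{proof}

In the next four lemmas, $Z$ is an irreducible subvariety of codimension
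$c\geq2$, with $2c+2k\leq N$. By Lemma~\ref{rank}, the set
$Z\setminus X^\circ$ has codimension at least three in $Z$. At a smooth point
$x\in Z$ we write $\NN_x=T_xX/T_xZ$. The following lemma holds in any
characteristic.

\begin{lem}\label{curves}
Let $x\in Z$, and let $v_1,\ldots,v_r\in T_xX$, with $r\leq c$. Suppose that
$v_1,\ldots,v_\rho$ lie in $u\otimes Q_x$, for some nonzero $u$. Then there
are an integral projective curve $C\subseteq Z$ through $x$, and a
homomorphism
$$
\theta:\O_C(1)^{\oplus\rho}\oplus\O_C^{\oplus(r-\rho)}\longrightarrow T_X|_C
$$
which at $x$ takes generators of the summands to $v_1,\ldots,v_r$.
\end{lem}

\begin{proof}
Put $\Lambda=\Lambda_u$. Since $T_\Lambda(-1)$ and $T_G$ are globally
generated, the $v_l$ extend to a homomorphism
$\O_\Lambda(1)^{\oplus\rho}\oplus\O_\Lambda^{\oplus(r-\rho)}\to T_G|_\Lambda$.
Its composition with $dF$ consists of $r$ sections of line bundles on
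$X\cap\Lambda$, all vanishing at $x$. As $Z$ has codimension $c+1$ in $G$,
their common zero locus in $Z\cap\Lambda$ has dimension at least
$N-k-(c+1)-r\geq1$ at $x$. Any integral curve through $x$ in this locus
will do.
\end{proof}

\begin{lem}\label{types}
At least one of the following holds:
\begin{enumerate}
\item[(a)] For general $x\in Z$ there is $u\in U_x^*$ such that the map
$(u\otimes Q_x)\cap T_xX\to\NN_x$ has rank at least two.
\item[(b)] For general $x\in Z$, the set of decomposable tensors in $T_xX$
maps onto $\NN_x$. Moreover, $\ord_Z\bb\leq m$.
\item[(c)] $(d-1)\ord_Z\bb\leq m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu=\ord_Z\bb$; we may assume that $\mu>0$. The Taylor terms of order
$\mu$ of a general member of $\H$ define a nonzero section
$\phi\in H^0\big(Z,{\rm Sym}^\mu(\Omega_X)\otimes\O_Z(m)\big)$. At a general
point $x$, its value is a nonzero form of degree $\mu$ on $\NN_x$. Let $K$ be
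the kernel of $Q\to U(d)$ on $X^\circ$, so that $U^*\otimes K\subset T_X$.

Suppose first that $U_x^*\otimes K_x\subseteq T_xZ$ for general $x\in Z$. On
$X^\circ$ we have $T_G/(U^*\otimes K)\simeq U^*\otimes U(d)$, and $dF$
corresponds to the trace. Hence
$$
\E:=T_X/(U^*\otimes K)\simeq\mathfrak{sl}(U)(d).
$$
Over $Z\cap X^\circ$, the section $\phi$ takes values in the subbundle
${\rm Sym}^\mu(\E^*)(m)$. The bundle $\E(1-d)$ is globally generated, being a
direct summand of $U^*\otimes U(1)\simeq U^*\otimes\wedge^{k-1}U^*$.
Evaluating $\phi$ on a general section of it, we get a nonzero section of
$\O(m-\mu(d-1))$ on $Z\cap X^\circ$. This set contains a complete curve
through its general point, so (c) holds.

Otherwise, for general $x\in Z$ there is $q\in K_x$ such that
$u\otimes q\notin T_xZ$ for general $u\in U_x^*$. The condition in (a) is
open on the smooth locus of $Z\cap X^\circ$, so we may assume that it fails
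at $x$. Then for general $u$, the image of $(u\otimes Q_x)\cap T_xX$ in
$\NN_x$ is spanned by $u\otimes q$.

Let $u_1,\ldots,u_k$ be a general basis of $U_x^*$, and put
$u_0=u_1+\dots+u_k$. Since $x\in X^\circ$, there is a basis
$q_1,\ldots,q_{N-k}$ of $Q_x$ such that $dF(u_j\otimes q_l)=\delta_{jl}$. The
space $T_xX$ is spanned by the tensors $u_j\otimes q_l$ with $j\neq l$,
together with the tensors $u_0\otimes(q_j-q_1)$ with $j\leq k$. It follows
that $U_x^*\otimes q$ maps onto $\NN_x$, which is the first assertion in (b).

In particular, $\phi(x)$ is nonzero on some decomposable $v\in T_xX$. We apply
Lemma~\ref{curves} to $v$, with $r=\rho=1$. The pull-back of $\phi$ by
$\theta$ is a nonzero section of $\O_C(m-\mu)$, hence $\mu\leq m$.
\end{proof}

\begin{lem}\label{typea}
Suppose that {\rm (a)} holds. Let $s,t>0$ satisfy $s+t<2$, and assume that
$(X,t\D)$ is log terminal at the generic point of $Z$. Then
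$$
t\ord_E\D+s\ord_EI_Z<A(E)
$$
for every divisor $E$ with center $Z$.
\end{lem}

\begin{proof}
Choose $r\geq1$ such that $rt/m$ and $rs$ are integers, and put
$\a=\bb^{rt/m}I_Z^{rs}$. If the assertion fails, then
$\J(\a^{1/r})\subseteq I_Z$. We reduce modulo $p\gg0$; condition (a) is
preserved, since it is open. Lemma~\ref{modp}(1) gives
\begin{equation}\label{contain}
\bb^{a}\,I_Z^{a'}\subseteq I_Z^{[p]},
\qquad\text{where } a=\frac{rt}{m}\lceil p/r\rceil,\quad a'=rs\lceil p/r\rceil.
\end{equation}
For some $t'>t$, the pair $(X,t'\D)$ is still log terminal at the generic
point of $Z$. By Lemma~\ref{modp}(2), applied to $\bb$ and $t'/m$, there is a
product $h$ of $a$ sections of $\H$ such that $j=o_x(h)$ is finite for general
$x\in Z$. Let $\phi$ be the section given by Lemma~\ref{leading}, with $b=am$.

At a general $x\in Z$, choose $v_1,\ldots,v_c\in T_xX$ mapping to a basis of
$\NN_x$, with $v_1$ and $v_2$ in the same space $u\otimes Q_x$. We apply
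Lemma~\ref{curves}, with $r=c$ and $\rho=2$. By Lemma~\ref{leading}(2), the
pull-back of $\phi$ by $\theta$ is a nonzero section of
$$
\bigoplus_{|\alpha|=j,\ \alpha_l<p}\O_C(am-\alpha_1-\alpha_2),
$$
where $\alpha=(\alpha_1,\ldots,\alpha_c)$. Some summand has nonnegative
degree, so
$$
j\leq am+(c-2)(p-1).
$$

On the other hand, take coordinates at $x$ in which $Z$ is defined by
$z_1,\ldots,z_c$. The Taylor expansion of $h$ contains a monomial of degree
$j$ in $z_1,\ldots,z_c$ with all exponents less than $p$. Multiplying by the
complementary monomial, we obtain an element of $h\cdot I_Z^{c(p-1)-j}$ whose
expansion contains $(z_1\cdots z_c)^{p-1}$. This element does not lie in
$\mm_x^{[p]}$, so (\ref{contain}) implies
$$
a'>c(p-1)-j\geq2(p-1)-am.
$$
Dividing by $p$ and letting $p$ go to infinity gives $s\geq2-t$, a
contradiction.
\end{proof}

\begin{lem}\label{typeb}
Suppose that {\rm (b)} holds, that $\H$ is movable, and that $Z$ lies in its
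base locus $B$. Then $e_2(\bb,Z)\leq24m^2$.
\end{lem}

\begin{proof}
At a general $x\in Z$, the tangent cone $C_xB$ has codimension at least two in
$T_xX$. It is invariant under translation by $T_xZ$, by generic normal
flatness. Thus a general plane in $\NN_x$ meets $C_xB/T_xZ$ only at the origin.

Let $S\subseteq Z$ be a general surface section, so that $S\subset X^\circ$.
We use the residual construction with $i=2$, and with endomorphisms
$\xi_l=u_l\otimes v_l$ of rank one. Consider
$$
I=\{(x,u_1,v_1,u_2,v_2)\in S\times(V^*\times V)^2
\mid\xi_1F(x)=\xi_2F(x)=0\}.
$$
For $x\in S$, the bilinear form $(u,v)\mapsto(u\otimes v)F(x)$ has rank
$k\geq2$, so it defines an integral quadric. Every component of $I$ has
codimension at most two in the product, and therefore dominates $S$. It
follows that $I$ is irreducible and generically reduced, of dimension $4N$.
By (b), at a general point of $I$ the vectors $\xi_1(x)$ and $\xi_2(x)$ span a
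plane in $\NN_x$ which meets $C_xB/T_xZ$ only at the origin.

The projection $I\to(V^*\times V)^2$ is surjective, as $\O_S(d)$ is ample.
Its general fiber is therefore finite and reduced, and avoids any given proper
closed subset of $I$. Hence for general $u_l$ and $v_l$, the divisors
$\xi_1F=0$ and $\xi_2F=0$ meet $S$ transversally in $d^2\deg S$ smooth points
$x$, and the above condition on $\xi_1(x)$ and $\xi_2(x)$ holds at all of them.

At each such point $(x,0)$, the scheme $R$ is smooth with coordinates $\tau_1$
and $\tau_2$, and $\partial\psi/\partial\tau_l\equiv\xi_l(x)$ modulo $T_xZ$.
So $\psi$ is an immersion there, and its tangent plane meets $C_xB$ only at
the origin. Thus $(x,0)$ is isolated in $\psi^{-1}(B)$.

Let $h_1,h_2\in H^0(G,\O_G(m))$ lift the equations of two general members of
$\H$. The points $(x,0)$ are isolated common zeros of $P_1$, $P_2$,
$\psi^*h_1$ and $\psi^*h_2$ on $S\times\P^2$, each of multiplicity at least
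$e_2(\bb,Z)$. Since $\tau_1\xi_1+\tau_2\xi_2$ has rank at most two, we may take
$\ell=2$. The refined B\'ezout theorem and (\ref{degree}) give
$$
e_2(\bb,Z)\cdot d^2\deg S\leq d^2m^2(L^4)=24\,m^2d^2\deg S.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
We may assume that $Z$ lies in the base locus of $\H$. Let $t_0$ be the log
canonical threshold of $\D$ at the generic point of $Z$, and let $E$ be a
divisor which computes it. The center of $E$ contains $Z$. In order to bound
$t_0$, we may replace $Z$ by this center.

If $Z$ is a divisor, then $\H$ is not movable, and $t_0\geq1$ because
$\Pic(X)$ is generated by $\O_X(1)$, by the Lefschetz theorem. Otherwise we
use Lemma~\ref{types}. In case (a) we have $t_0\geq2$. Indeed, if $t_0<2$, we
apply Lemma~\ref{typea} with $s=2-t_0$ and let $t$ increase to $t_0$; this
gives $s\ord_EI_Z\leq0$, which is absurd. In case (c) we have
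$t_0\geq m/\ord_Z\bb\geq d-1\geq2$. In case (b), put
$\mu=\frac1m\ord_Z\bb\leq1$. Then $t_0\geq1/\mu\geq1$. If $\H$ is movable,
Lemma~\ref{typeb} and the second inequality in (\ref{local}) improve this to
$$
t_0\geq\frac1\mu+\frac{\mu}{24}\geq\frac{25}{24}.
$$

It remains to prove the assertion on non canonicity. Let $\H$ be movable, let
$Z$ be the original subvariety, so that $c\geq2$, and let $E$ be any divisor
with center $Z$. In cases (b) and (c), the multiplicity of $\D$ along $Z$ is
at most one, so $(X,\D)$ is canonical at the generic point of $Z$ (see
\cite{Ko}, 3.14.1). In case (a), we already know that $(X,\D)$ is log terminal
at this point. We apply Lemma~\ref{typea} with $t=1$, and let $s$ increase to
$1$. Since $\ord_EI_Z\geq1$, we get $\ord_E\D\leq A(E)-1$.
\end{proof}

\section{Global bounds for log canonical thresholds}

In this section we prove Theorem~\ref{intro2}, together with the following
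explicit version of its second assertion.

\begin{thm}\label{explicit}
Suppose that $N\geq10^6k$ and $3\leq d\leq N$. If $\H$ is movable, then
$(X,\frac{1001}{1000}\D)$ is log terminal.
\end{thm}

By the previous two sections, only non log terminal loci of small dimension
remain to be considered. For these we follow the argument of \cite{Zh},
Section~3.

\begin{prop}\label{points}
Suppose that $d\leq N$ and $0<t'<t$, and that $\dim\Nlt(t\D)\leq s$, where
$0\leq s<n$. If $(X,t'\D)$ is not log terminal, then
$$
\frac{t-t'}{t}\,(n-s)-1\leq\big(s+\lfloor t\rfloor+1\big)\log_2\binom Nk.
$$
\end{prop}

\begin{proof}
Fix $x\in\Nlt(t'\D)$, and let $Y$ be the intersection of $X$ with $s$ general
hyperplanes through $x$. This is a smooth variety of dimension $\nu=n-s$.
Away from $x$, the ideal $J=\J(Y,t\D|_Y)$ is the restriction of $\J(t\D)$, so
it defines a finite scheme. By the Restriction Theorem, $(Y,t'\D|_Y)$ is not
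log terminal at $x$ (for both facts, see \cite{Laz}, Section~9.5.A). Hence
(\ref{margin}) gives $\lc_x(J)\leq\kappa$, where $\kappa=t/(t-t')>1$.

We first bound the colength of $J$ at $x$ from below. As in \cite{dFEM1} and
\cite{dFEM2}, we pass to the completion and degenerate $J$ to an initial ideal
$J_0\subset\C[z_1,\ldots,z_\nu]$. The colength is unchanged, and the log
canonical threshold does not increase. By Howald's description of the
threshold of a monomial ideal \cite{Ho}, we can give the variables nonnegative
weights, with sum at most $\kappa$, so that every monomial in $J_0$ has weight
at least one. Let $r=\lceil\nu/\kappa\rceil-1$. The $r$ smallest weights have
sum at most $r\kappa/\nu<1$, so no squarefree monomial in the corresponding
variables lies in $J_0$. Therefore
$$
l(\O_Y/J)\geq2^r\geq2^{\nu/\kappa-1}.
$$

On the other hand, $\omega_Y\simeq\O_Y(d-N+s)$. For
$a=s+\lfloor t\rfloor+1$, Nadel's vanishing theorem gives $H^1(Y,J(a))=0$.
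Since $G$ is arithmetically Cohen-Macaulay, $Y$ is projectively normal, and
we get
$$
l(\O_Y/J)\leq h^0(Y,\O_Y(a))\leq\binom Nk^{a}.
$$
The proposition follows by comparing the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
We take $\lambda=1.04$, $t=1.02$, $t'=1.001$ and $i=360k$. Since
$\lambda<25/24$ and $2i+2k\leq N$, Theorem~\ref{small} shows that
$\Nlt(\lambda\D)$ has codimension greater than $i$. We have
$\frac{27}{4}\cdot\frac{\lambda t}{\lambda-t}=358.02$, so
Theorem~\ref{intro1} gives $\dim\Nlt(t\D)<720k$.

Suppose that $(X,t'\D)$ is not log terminal, and apply
Proposition~\ref{points} with $s=720k$. Put $\rho=N/k$. We have
$t/(t-t')<54$ and $\binom Nk\leq(3\rho)^k$. As $k\geq2$, we also have
$s+2\leq721k$ and $n-s-54\geq k^2(\rho-400)$. After dividing by $k^2$, we
obtain
$$
\frac{\rho-400}{54}\leq721\log_2(3\rho).
$$
For $\rho=10^6$ the left hand side exceeds $18000$, while the right hand side
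is less than $16000$. Their difference increases for $\rho\geq10^6$, so we
have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
Let $\lambda_0=1$ for the first assertion, and $\lambda_0=25/24$ for the
second. Choose positive rational numbers with
$\lambda_0-\epsilon<t'<t<\lambda<\lambda_0$, and an integer
$i_0>\frac{27}{4}\cdot\frac{\lambda t}{\lambda-t}$. If
$\rho=N/k\geq2i_0+2$, then Theorems~\ref{small} and~\ref{intro1} give
$\dim\Nlt(t\D)<2i_0k$. Consider the inequality in Proposition~\ref{points}
with $s=2i_0k$, divided by $k^2$. Its left hand side grows linearly in
$\rho$, and its right hand side at most logarithmically, uniformly in $k$.
Hence $(X,t'\D)$ is log terminal as soon as $\rho$ exceeds a constant
depending only on $\epsilon$.
\end{proof}

\begin{rmk}
A hyperplane section has log canonical threshold at most one. Thus the first
bound in Theorem~\ref{intro2} is asymptotically sharp.
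\end{rmk}

\section{Application to birational rigidity}

A Fano manifold $X$ of Picard number one is {\it birationally superrigid}
when the only birational maps from $X$ to total spaces of Mori fiber spaces
are isomorphisms. We use the Noether-Fano criterion in the following form
(see \cite{CS}, Theorem~1.26): $X$ is birationally superrigid if
$(X,\frac1m\H)$ is canonical for every movable linear system
$\H\subseteq|-mK_X|$.

We can now prove Theorem~\ref{intro3}, which we restate with its standard
consequences.

\begin{thm}\label{rigid}
Let $k\geq2$ and $N\geq10^6k$, and let $X\subset G(k,N)$ be a smooth
hypersurface of degree $N-1$. Then $X$ is birationally superrigid. In
particular, $X$ is not rational, $\Bir(X)=\Aut(X)$, and two such
hypersurfaces are birational only if they are isomorphic.
\end{thm}

\begin{proof}
By adjunction and the Lefschetz theorem, $\O_X(-K_X)\simeq\O_X(1)$ generates
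$\Pic(X)$. Let $\H\subseteq|\O_X(m)|$ be movable, and suppose that $(X,\D)$ is
not canonical. Choose a divisor $E$ over $X$ such that $\ord_E\D>A(E)-1$.
Theorem~\ref{explicit} gives
$$
A(E)-1<\ord_E\D<\frac{1000}{1001}\,A(E),
$$
hence $A(E)\leq1000$. On a smooth variety, the codimension $c$ of the center
of $E$ is at most $A(E)$. Therefore $2c+2k\leq2000+2k\leq N$, and by
Theorem~\ref{small}(2) the center of $E$ is not a center of non canonicity.
This contradiction shows that $(X,\D)$ is canonical, and the Noether-Fano
criterion applies.
\end{proof}

\begin{rmk}
By the Lefschetz theorem, the varieties in Theorem~\ref{rigid} have fourth
Betti number equal to two. They are therefore not isomorphic, and hence not
birational, to any smooth Fano complete intersection in a projective space.
\end{rmk}

\begin{rmk}\label{range}
Theorem~\ref{intro1} holds on every Grassmannian. It reduces the problem to
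loci whose codimension or dimension is at most a constant multiple of $k$.
The assumption that $N/k$ is large is used for both kinds of loci: in
Section~2, to find curves inside the linear spaces $\Lambda_u$ and to avoid
$X\setminus X^\circ$, and in Section~3, to make the count of sections
effective. Our arguments do not decide whether Theorem~\ref{rigid} holds, for
instance, in $G(k,2k)$.
\end{rmk}

\end{document}
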